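\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\D}{\operatorname{D}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
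\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Trd}{Trd}
\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\sEnd}{\underline{\End}}

\begin{document}

\title{Derived equivalences from the neighborhood of an ample divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Lefschetz hyperplane theorem for derived equivalences. Let $X$ be a Calabi--Yau manifold of dimension at least three, and let $H$ be an ample divisor in a smooth projective variety $Y$. A fully faithful functor to $\D^b(X)$ from the complexes on $Y$ supported along $H$ extends to an equivalence $\D^b(Y)\simeq \D^b(X)$, provided that it does not send points to numerically trivial objects.

The proof rests on a purity theorem for dg-categories: a Calabi--Yau category over a smooth non-uniruled variety of the same dimension can be recognized at the generic point. We also apply this theorem to the phases of a Landau--Ginzburg model.
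\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We show that a derived equivalence between Calabi--Yau manifolds needs to be constructed only in the formal neighborhood of one ample divisor. The argument brings together three older results:
\begin{itemize}
\item Grothendieck's Lefschetz theorems, which extend vector bundles away from the formal neighborhood of an ample divisor \cite{SGA2},
\item purity of the branch locus, and its analogue for algebras which are projective over their centers \cite{AG60}, and
\item Higman's criterion, by which a Frobenius algebra with invertible Casimir element is separable \cite{Hi55}.
\end{itemize}

By a \emph{Calabi--Yau manifold} we mean a smooth connected complex projective variety $X$ with $\omega_X\simeq\cO_X$ and $H^1(X,\cO_X)=0$. Bondal and Orlov \cite{BO02} and Kawamata \cite{Kaw02} conjecture that birational Calabi--Yau manifolds are derived equivalent. Halpern-Leistner's categorical Kirwan surjectivity gives such an equivalence between generic torus quotients of one smooth equivariantly Calabi--Yau variety \cite{HL15}; see also \cite{BFK19}. Other known cases include threefolds \cite{Br02}, symplectic resolutions locally on the base \cite{Ka08}, moduli of sheaves on K3 surfaces \cite{HL20}, and hyperk\"ahler varieties of $K3^{[n]}$ and generalized Kummer type \cite{MSYZ,DWZ26}.

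Each of these results uses special geometry. A general birational map provides only an equivalence over an open subset, and one can ask how far such an equivalence must be extended by hand before the rest is automatic. Our answer is that one ample divisor is enough. Write $\D^b_H(Y)$ for the complexes whose cohomology is set-theoretically supported on $H$.

\begin{thm}[derived Lefschetz theorem, preliminary statement]\label{thm_prelim}
Let $X$ be a Calabi--Yau manifold of dimension $n\geq 3$, and let $H$ be an effective ample divisor in a smooth connected projective variety $Y$. Let
$$\iota:\D^b_H(Y)\to\D^b(X)$$
be a fully faithful dg-functor such that $\iota(\cO_y)$ is not numerically trivial for some $y\in H$. Then $\iota$ extends to an equivalence $\D^b(Y)\simeq\D^b(X)$.
\end{thm}

\begin{rem}
The full statement, Theorem \ref{thm_main}, allows an abstract Calabi--Yau category in place of $\D^b(X)$. It also covers $n=2$, where a Brauer class appears.
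\end{rem}

The usual test for an integral functor to be fully faithful involves all pairs of points of $Y$ \cite{BO95}. Theorem \ref{thm_prelim} shows that for the existence of an equivalence, the points of $H$ suffice.

\begin{cor}\label{cor_criterion}
Let $X$, $Y$, and $H$ be as above, and let $\Phi:\D^b(Y)\to\D^b(X)$ be an integral functor which does not send points to numerically trivial objects. If
$$\Ext^\ast(\cO_y,\cO_{y'})\to\Ext^\ast(\Phi\cO_y,\Phi\cO_{y'})$$
is an isomorphism for all $y,y'\in H$, then $\D^b(Y)\simeq\D^b(X)$. In particular this holds if the map is an isomorphism for all $y,y'$ outside a finite subset of $Y$.
\end{cor}

The functor $\Phi$ itself need not be an equivalence. For example, adding a skyscraper sheaf to the kernel of an equivalence does not affect a general divisor. Nothing is assumed at the bad points, and the proof must produce the correct point objects there.

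It does so in two steps. First we construct an autoequivalence of $\D^b(X)$ which imitates $\cO_Y(H)$, and we show that all sections of $\cO_Y(mH)$ act on it. This makes $\D^b(X)$ into a sheaf of categories over $Y$. The second step is the following theorem, which plays the part of purity of the branch locus.

\begin{thm}[categorical purity, preliminary statement]\label{thm_purity_prelim}
Let $X$ be a Calabi--Yau manifold, and let $Y$ be a smooth connected projective variety of the same dimension which is not uniruled. Suppose that $\Perf(Y)$ acts on $\D^b(X)$, that over some nonempty open $U\subset Y$ this module becomes $\Perf(U)$, and that some object of $\D^b(X)$ has nonzero rank over $U$. Then $\D^b(X)\simeq\D^b(Y)$.
\end{thm}

The complement of $U$ may contain divisors, and no $t$-structure or tilting object is involved. Theorem \ref{thm_purity} is more general: it allows twisting, a nontrivial canonical bundle, and an action of an ambient variety in place of $Y$. In Section \ref{sect_applications} we combine it with \cite{HL15} to identify a phase of a Landau--Ginzburg model from its behavior at the generic point.

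\subsection{Author's note}

This paper does not prove the conjecture of Bondal, Orlov, and Kawamata. It reduces the conjecture to the construction of a functor along one ample divisor, and I do not know how to carry out that construction for a general flop.

Several ingredients have close precedents. For ordinary algebras, the passage from Azumaya in codimension one to Azumaya on the smooth locus goes back to \cite{AG60}; see also \cite{BG97}. Those arguments use depth and determinants, and they do not apply directly to dg-algebras with cohomology in many degrees. The Casimir element used here instead is Higman's. Its categorical form, that a functor of invertible quantum dimension is separable, is the basis of the orbifold equivalences of Carqueville and Runkel \cite{CR16}. The categories in Theorem \ref{thm_purity} are relatives of Kuznetsov's crepant categorical resolutions \cite{Ku08}. The description of $\cO_Y(H)$ as a twist around $H$, which motivates Section \ref{sect_action}, appears in \cite{Ad16,HLS16}.

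\subsection{Notation}

The ground field is $k=\mathbb{C}$. A \emph{category} is a small, idempotent complete, pretriangulated dg-category, regarded as a stable $\infty$-category. Functors and tensor products are derived. A category is \emph{proper} if $\Ext^\ast(E,F)$ has finite total dimension for all $E,F$. It is \emph{Calabi--Yau of dimension $n$} if it is proper, has a classical generator, and $[n]$ is a Serre functor on its homotopy category.

The Hochschild cohomology $\HH^\ast(\cC)$ is the $\Ext$ algebra of the identity in $\Fun(\cC,\cC)$. For $\alpha\in H^2_{\text{\'et}}(Y,\Gm)$ we write $\Perf(Y,\alpha)$ for the $\alpha$-twisted perfect complexes. We write $\Gamma_H$ for the derived subsheaf with supports in $H$.

\section{The main theorem}\label{sect_main}

We first fix the language of categories over a variety. We then state the two results on which the main theorem depends and deduce the theorem from them. They are proved in Sections \ref{sect_purity} and \ref{sect_action}.

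\subsection{Categories over a variety}

Let $P$ be a smooth connected projective variety. A \emph{$P$-linear category} $\cC$ is a module over $\Perf(P)$. For $U\to P$ we put $\cC_U=\Perf(U)\otimes_{\Perf(P)}\cC$. An object $G$ is a \emph{local generator} if the objects $V\otimes G$, for $V\in\Perf(P)$, generate $\cC$. We use the following standard facts \cite{BFN10,To12,Pe19}.
\begin{enumerate}[label=(P\arabic*)]
\item There are complexes $\sHom(E,F)\in\D_{qc}(P)$, compatible with composition and base change, such that $\RHom(V,\sHom(E,F))\simeq\RHom(V\otimes E,F)$. If $\cC$ is proper they are perfect, because $P$ is smooth and projective \cite{TV07}. \label{P1}
\item If $G$ is a local generator and $U\to P$ has affine source, then $\cC_U$ is the category of perfect modules over $R\Gamma(U,\sEnd(G)|_U)$. \label{P2}
\item The assignment $U\mapsto\cC_U$ satisfies \'etale descent. \label{P3}
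\item For $U\subset P$ open, an object of $\cC_U$ comes from $\cC$ if and only if its class comes from $K_0(\cC)$ \cite{Ne92,Th97}. \label{P4}
\end{enumerate}

We also use To\"en's theorem on derived Azumaya algebras \cite{To12}. Let $A$ be a dg-algebra over a commutative ring $R$ which is perfect with full support, and suppose $A\otimes_RA^{op}\to\REnd_R(A)$ is a quasi-isomorphism. Then \'etale locally $A\simeq\REnd_R(V)$ for a perfect complex $V$ with full support.

\begin{defn}
A $P$-linear category $\cC$ is \emph{Gorenstein of dimension $n$, with canonical bundle} $\cL\in\operatorname{Pic}(P)$, if it is proper, has a local generator $G$, and $\cL[n]\otimes(-)$ is a Serre functor on its homotopy category. Its \emph{support} is the support $Y\subset P$ of $\sEnd(G)$, with the reduced structure.
\end{defn}

\begin{defn}
Let $U\to P$ be \'etale. A \emph{trivialization} of $\cC$ over $U$ is a local generator $E\in\cC_U$ such that $\sEnd(E)\simeq\cO_{Y\times_PU}$ as $\cO_U$-algebras. The \emph{geometric locus} is the open subset of $Y$ over which trivializations exist \'etale locally.
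\end{defn}

\begin{lem}\label{lem_gerbe}
Suppose $Y$ is smooth, and let $U\subset P$ be an open subset such that $Y\cap U$ lies in the geometric locus. Then $\cC_U\simeq\Perf(Y\cap U,\alpha)$ as $U$-linear categories, for some $\alpha$.
\end{lem}

\begin{proof}
A trivialization $E$ over $U'$ gives an equivalence $\sHom(E,-):\cC_{U'}\to\Perf(Y\times_PU')$. This equivalence takes any other trivialization to an invertible complex, so locally the two differ by a shift. The local isomorphism classes of trivializations thus form a $\mathbb{Z}$-torsor on $Y\cap U$, which is trivial because $Y$ is normal. Choose a section.

Trivializations in the chosen class have no negative $\Ext$ groups between them, so they form a $\Gm$-gerbe on $Y\cap U$. The equivalences $\sHom(E,-)$ are natural in $E$. By \ref{P3} they glue to an equivalence with the twisted perfect complexes on this gerbe.
\end{proof}

When $Y$ is smooth and connected and the geometric locus is nonempty, the lemma assigns to each object of $\cC$ a \emph{rank}, well defined up to a common sign.

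\subsection{Statement and proof of the main theorem}

\begin{thm}[categorical purity]\label{thm_purity}
Let $\cC$ be a $P$-linear category which is Gorenstein of dimension $n$ with canonical bundle $\cL$. Assume that its support $Y$ is smooth and connected of dimension $n$, that its geometric locus is nonempty, and that some object has nonzero rank. Then:
\begin{enumerate}
\item the line bundle $\cL|_Y\otimes\omega_Y^{-1}$ has a nonzero section;
\item if this line bundle is trivial, there is an orthogonal decomposition of $P$-linear categories
$$\cC\simeq\Perf(Y,\alpha)\times\cJ,$$
where $\cJ$ is supported on a proper closed subset of $Y$.
\end{enumerate}
In the second case $\cJ=0$ whenever $\HH^0(\cC)=k$.
\end{thm}

If $Y$ is not uniruled, then $K_Y\cdot H^{n-1}\geq0$ for every ample $H$ \cite{MM86}, so a nonzero anticanonical section has no zeros. Thus Theorem \ref{thm_purity_prelim} is the case $P=Y$ and $\cL=\cO_Y$. There the class $\alpha$ vanishes on an open set, and hence on the smooth variety $Y$.

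\begin{prop}\label{prop_action}
Let $\cC$ be a Calabi--Yau category of dimension $n\geq2$ such that
\begin{equation}\label{eqn_HH}
\HH^{i}(\cC)=0\text{ for }i<0,\qquad\HH^0(\cC)=k,\qquad\HH^1(\cC)=0.
\end{equation}
Let $H$ be an effective ample divisor in a smooth connected projective variety $Y$ of dimension $n$, and let $\iota:\D^b_H(Y)\to\cC$ be fully faithful. Then $\cC$ has a $Y$-linear structure for which $\iota$ is $Y$-linear, and for which $\cO_H\otimes E$ lies in the essential image of $\iota$ for every $E\in\cC$.
\end{prop}

The category $\D^b(X)$ of a Calabi--Yau manifold satisfies \eqref{eqn_HH}. Indeed $\HH^1(X)=H^1(\cO_X)\oplus H^0(T_X)$, and $h^0(T_X)=h^{n-1,0}=h^{0,1}=0$. So Theorem \ref{thm_prelim} is a special case of the following.

\begin{thm}[derived Lefschetz theorem]\label{thm_main}
Let $\cC$ be a Calabi--Yau category of dimension $n\geq2$ satisfying \eqref{eqn_HH}. Let $H$ be an effective ample divisor in a smooth connected projective variety $Y$, and let $\iota:\D^b_H(Y)\to\cC$ be fully faithful. Assume that $\chi(F,\iota\cO_y)\neq0$ for some $F\in\cC$ and some $y\in H$. Then $\omega_Y\simeq\cO_Y$, and $\cC\simeq\Perf(Y,\alpha)$ for a Brauer class $\alpha$. If $n\geq3$, then $\alpha=0$ and $\iota$ extends to an equivalence $\D^b(Y)\simeq\cC$.
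\end{thm}

\begin{proof}
Put $\cT=\D^b_H(Y)$. Both $[n]$ and $\omega_Y[\dim Y]\otimes(-)$ are Serre functors on $\cT$. Evaluating them on $\cO_H$ gives $\dim Y=n$ and $\omega_Y|_H\simeq\cO_H$, so $K_Y\cdot H^{n-1}=0$. Give $\cC$ the $Y$-linear structure of Proposition \ref{prop_action}. It is then Gorenstein with canonical bundle $\cO_Y$. Let $G$ be a generator and put $\cA=\sEnd(G)$.

Fix $y\in H$. By \ref{P1} the functors $\cT_y\to\Perf(k)$ and $\cT_y\to\cC_y$ are fully faithful. The first is nonzero, hence an equivalence. The image of the second contains $(\cO_H\otimes G)_y\simeq G_y\oplus G_y[1]$, so it is an equivalence too. Hence the fiber of $\cA$ at $y$ is the endomorphism algebra of a nonzero finite-dimensional complex. By Nakayama's lemma $\cA$ is Azumaya near $y$. Therefore the support of $\cC$ is $Y$, and by To\"en's theorem the geometric locus contains $H$.

In a trivialization near $y$, the object $\iota\cO_y$ is a complex supported at $y$, with endomorphism ring $k$ and no negative self-extensions. Such a complex is a shift of the skyscraper sheaf. It follows that $\chi(F,\iota\cO_y)$ is the rank of $F$ up to sign, so Theorem \ref{thm_purity} applies. The nonzero section of $\omega_Y^{-1}$ has no zeros, since $K_Y\cdot H^{n-1}=0$. Thus $\omega_Y\simeq\cO_Y$ and $\cC\simeq\Perf(Y,\alpha)$.

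Now let $n\geq3$. Regard $\iota$ as a $Y$-linear functor to $\Perf(Y,\alpha)$, and put $M_m=\iota(\cO_{mH})$. For $y\in H$, linearity gives
$$\cO_y\otimes M_m\simeq\iota\cO_y\oplus\iota\cO_y[1].$$
So near $y$ the complex $M_m$ is a shift of a two-term complex $f:\cO\to\cO$, and $f\neq0$ because $M_m$ is supported on $H$. Since $\cH^0\sEnd(M_m)\simeq\cO_{mH}$, the function $f$ is an equation for $mH$. The shift is locally constant and independent of $m$, and $H$ is connected. After one global shift we may therefore assume that each $M_m$ is an $\alpha$-twisted line bundle on $mH$. The exact sequences
$$0\to M_1(-mH)\to M_{m+1}\to M_m\to0$$
show that these form a twisted line bundle $\widehat M$ on the completion $\widehat Y$ of $Y$ along $H$.

Choose a nonzero $\alpha$-twisted vector bundle $E$ on $Y$ \cite{dJ}. Then $E^\vee\otimes\widehat M$ is an ordinary vector bundle on $\widehat Y$ with an action of $\sEnd(E^\vee)$. Because $n\geq3$, the effective Lefschetz theorem \cite[Expos\'e XII]{SGA2} says that completion is an equivalence from germs along $H$ of vector bundles on $Y$ to vector bundles on $\widehat Y$. So both the bundle and the action are algebraic near $H$. By Morita equivalence, $\widehat M$ is the completion of a twisted line bundle on an open neighborhood of $H$. Its reflexive extension is a twisted line bundle $M$ on $Y$. Hence $\alpha=0$, and $(-)\otimes M:\D^b(Y)\to\cC$ is an equivalence.

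It remains to compare this equivalence with $\iota$. Extend $\iota$ by colimits to quasicoherent complexes supported on $H$. For such a complex $N$ we have $N\simeq N\otimes\Gamma_H\cO_Y$, so $\iota(N)\simeq N\otimes\iota(\Gamma_H\cO_Y)$ naturally in $N$. Finally,
$$\iota(\Gamma_H\cO_Y)\simeq\varinjlim M_m(mH)[-1]\simeq\Gamma_HM,$$
because the transition maps are induced by the equation of $H$. Thus $\iota(N)\simeq N\otimes M$.
\end{proof}

\section{Homological structures on a Gorenstein category}\label{sect_purity}

In this section we prove Theorem \ref{thm_purity}, whose hypotheses are in force throughout.

Here is the idea. Serre duality makes the endomorphism algebra of a generator into a Frobenius algebra over each local ring of $Y$. Its Casimir element is central, and its value can be computed at the generic point. If that value is a unit, then the Casimir element is invertible on the one block which meets the generic point. That block is separable, and a separable algebra cannot degenerate.

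\subsection{A generator and its trace}

Let $\eta$ be the generic point of $Y$ and let $K=k(Y)$.

\begin{lem}\label{lem_generator}
There is a local generator $G$ such that the stalk of $\cA=\sEnd(G)$ at $\eta$ is a central simple $K$-algebra $B$, placed in degree $0$.
\end{lem}

\begin{proof}
Let $F$ have nonzero rank. By Lemma \ref{lem_gerbe}, the stalk of $\cC$ at $\eta$ is the perfect derived category of a central division algebra over $K$. Hence there is a section $s$ of an ample line bundle on $P$, not vanishing at $\eta$, with the following property. Over $U=\{s\neq0\}$ we have $\cC_U\simeq\Perf(Y\cap U,\alpha)$, and $F|_U$ is a sum of shifts of a single nonzero twisted vector bundle $E_0$.

After shifting $F$ we have $[F|_U]=m[E_0]$ with $m>0$. By \ref{P4}, the bundle $E_0^{\oplus m}$ extends to an object $E\in\cC$. Let $G_0$ be any local generator, and put
$$G=E\oplus(\Cone(s)\otimes G_0).$$
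Suppose $\sHom(G,M)=0$ for an object $M$ of the ind-completion of $\cC$. Then $s$ acts invertibly on $\sHom(G_0,M)$, and this complex vanishes on $U$ because $E_0$ is a local generator there. So $M=0$. Thus $G$ is a local generator, and its second summand vanishes at $\eta$.
\end{proof}

Fix such a $G$. Let $c$ be the codimension of $Y$ in $P$, and put $\Omega=\omega_P\otimes\cL^{-1}[c]$. Serre duality on $P$ reads
\begin{equation}\label{eqn_duality}
\Hom(M,\Omega)\simeq H^n(P,\cL\otimes M)^\vee\qquad\text{for }M\in\Perf(P).
\end{equation}
Serre duality on $\cC$ gives traces $\tr_E:\Hom(E,\cL\otimes E[n])\to k$. By \eqref{eqn_duality}, each of these is a morphism $t_E:\sEnd(E)\to\Omega$. Put $t=t_G$. The shriek pullback of $\Omega$ to $Y$ is $\omega_Y\otimes\cL^{-1}$, so the stalk of $t$ at $\eta$ is a $K$-linear map
$$t_\eta:B\to(\omega_Y\otimes\cL^{-1})_\eta.$$

\begin{lem}\label{lem_trace}
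The pairing $\cA\otimes\cA\to\cA\xrightarrow{t}\Omega$ is perfect. Moreover $t_\eta=\theta\cdot\Trd$, where $\Trd$ is the reduced trace and $\theta$ is a nonzero rational section of $\omega_Y\otimes\cL^{-1}$.
\end{lem}

\begin{proof}
Apply $\Hom(V,-)$ to the adjoint map $\cA\to\sHom(\cA,\Omega)$, for $V\in\Perf(P)$. By \eqref{eqn_duality} the result is the map
$$\Hom(G,V^\vee\otimes G)\to\Hom(V^\vee\otimes G,\cL\otimes G[n])^\vee$$
given by composition and $\tr_G$. This is an isomorphism by Serre duality on $\cC$, which proves the first claim.

Let $\cO(1)$ be very ample on $P$, and let $f:G\to G(m)$ be a morphism. Composing with $f$ on one side or the other, and then applying $t_G$ or $t_{G(m)}$, gives two morphisms $\sHom(G(m),G)\to\Omega$. Under \eqref{eqn_duality} they correspond to the same functional, by naturality of Serre duality on $\cC$. So they are equal.

Trivialize $\cO(m)$ at $\eta$ by a global section, and let $t'_\eta$ be the resulting functional on $B$ defined by $t_{G(m)}$. We have shown that $t_\eta(ba)=t'_\eta(ab)$ for all $b\in B$, whenever $a\in B$ comes from a morphism $G\to G(m)$. For $m\gg0$ these elements span $B$ over $K$, by Serre vanishing. Taking $a=1$ gives $t'_\eta=t_\eta$, so $t_\eta$ vanishes on commutators. It is therefore a multiple of the reduced trace, and the multiple is nonzero by the first claim.
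\end{proof}

We will see that $\theta^{-1}$ is the section required in part (1) of the theorem.

\subsection{The Casimir element}

\begin{prop}\label{prop_local}
Let $R$ be a henselian regular local $k$-algebra with residue field $k$ and fraction field $Q$. Let $A$ be a dg-algebra over $R$ which is perfect as an $R$-module, and let $\tau:A\to R$ be a morphism in $\D(R)$ such that the pairing $\tau(ab)$ is perfect. Suppose that $A\otimes Q$ is a central simple $Q$-algebra in degree $0$, on which $\tau=\theta\cdot\Trd$. Then $\theta^{-1}\in R$. If $\theta^{-1}$ is a unit, then
$$A\simeq\REnd_R(V)\times A'',$$
where $V$ is a perfect complex with full support and $A''\otimes Q=0$.
\end{prop}

\begin{proof}
Let $Z\subset H^0(A)$ consist of the elements which are central in $H^\ast(A)$. This is a finite commutative $R$-algebra with $Z\otimes Q=Q$. As $R$ is henselian, $Z$ is a product of local rings, exactly one of which is not torsion. Call that factor $Z'$, and let $e$ be its idempotent. Since $e$ is central in $H^\ast(A)$, the modules $eA$ and $(1-e)A$ are mutually orthogonal. Hence $A\simeq A'\times A''$ with $A''\otimes Q=0$, and $\tau$ defines a perfect pairing on $A'$. Since $R$ is normal, the image of $Z'\to Q$ is $R$.

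Left multiplication is a morphism of $A'$-bimodules
$$A'\to\REnd_R(A')\simeq A'\otimes_R(A')^\vee .$$
The map of right modules $A'\to(A')^\vee$ which sends $1$ to $\tau$ is an isomorphism. We obtain morphisms in $\D(A'\otimes_RA'^{op})$,
\begin{equation}\label{eqn_casimir}
A'\xrightarrow{\ \delta\ }A'\otimes_RA'\xrightarrow{\ \mu\ }A',
\end{equation}
where $\mu$ is the product. On cohomology, $\mu\delta$ is multiplication by the element $z=\mu\delta(1)\in Z'$.

We compute the image of $z$ in $Q$ after passing to a splitting field, where the algebra consists of $d\times d$ matrices. The basis dual to the matrix units $e_{ab}$ is $\theta^{-1}e_{ba}$, so
$$z=\sum_{a,b}e_{ab}\cdot\theta^{-1}e_{ba}=d\,\theta^{-1}.$$
As $d$ is invertible in $k$, this shows that $\theta^{-1}\in R$.

Suppose now that $\theta^{-1}$ is a unit. The ring $Z'$ is local and surjects onto $R$, so $z$ is a unit. Thus \eqref{eqn_casimir} exhibits the bimodule $A'$ as a retract of $A'\otimes_RA'$.

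Put $\bar A=A'\otimes_Rk$ and $\Lambda=H^\ast(\bar A)$. By the K\"unneth formula, $\Lambda$ is a bimodule retract of $\Lambda\otimes_k\Lambda$, so every graded $\Lambda$-module is projective. The only finite-dimensional $\mathbb{Z}$-graded division algebra over $k$ is $k$ itself. Hence $\Lambda$ is a product of $m$ algebras of the form $\End(V_i)$, with each $V_i$ a nonzero graded vector space. Choose a primitive idempotent in each factor. The corresponding $\bar A$-modules are exceptional, mutually orthogonal, and generate, so $\Perf(\bar A)\simeq\Perf(k)^{m}$.

The Hochschild complex $A'\otimes_{A'\otimes_RA'^{op}}A'$ is a retract of $A'$, so it is perfect over $R$. It commutes with base change. By Morita invariance its Euler characteristic is $m$ at the closed point and $1$ at the generic point. Hence $m=1$.

It follows that $A'\otimes_RA'^{op}\to\REnd_R(A')$ is an isomorphism at the closed point, and therefore an isomorphism by Nakayama's lemma. So $A'$ is Azumaya. As $R$ is strictly henselian, To\"en's theorem gives $A'\simeq\REnd_R(V)$.
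\end{proof}

\begin{lem}\label{lem_nilpotent}
In the second case of Proposition \ref{prop_local}, the kernel $I'$ of $Z'\to R$ is nilpotent.
\end{lem}

\begin{proof}
Let $\mathfrak p\subset R$ be a prime, and let $R'$ be the henselization of $R_{\mathfrak p}$. Two nonzero perfect complexes over a local ring are never orthogonal. So $H^\ast\REnd(V\otimes R')$ has no nontrivial central idempotent, and the finite $R'$-algebra $Z'\otimes R'$ is local. Thus $Z'$ has just one prime over $\mathfrak p$. That prime contains $I'$, because $Z'/I'=R$. Hence $I'$ lies in every prime of the noetherian ring $Z'$.
\end{proof}

\subsection{Proof of the purity theorem}

\begin{proof}[Proof of Theorem \ref{thm_purity}]
Fix a closed point $y\in Y$. Choose local coordinates $x_1,\dots,x_n,v_1,\dots,v_c$ on $P$ at $y$ such that $Y=\{v=0\}$. Let $S$ and $R=S/(v)$ be the henselian local rings of $P$ and $Y$ at $y$. The coordinates $x_i$ define a section $R\to S$. Put $A=\cA\otimes S$. Its cohomology is finitely generated and is killed by a power of $(v)$, so $A$ is perfect over $R$.

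Trivialize $\cL$ and $\omega_P$ near $y$. The morphism $t:A\to S[c]$ factors through $R\Gamma_{(v)}(S)[c]=H^c_{(v)}(S)$. Taking the coefficient of $(v_1\cdots v_c)^{-1}$ gives an $R$-linear residue $H^c_{(v)}(S)\to R$, and hence a morphism $\tau:A\to R$. For every bounded coherent complex $M$ supported on $Y$, the residue induces an isomorphism
$$\RHom_S(M,S[c])\simeq\RHom_R(M,R).$$
It suffices to check this for $M=R$, where it follows from the Koszul resolution. The residue is also the identity on the copy of $R$ annihilated by $(v)$.

By Lemma \ref{lem_trace}, then, $\tau$ defines a perfect pairing and equals $\theta\cdot\Trd$ at the generic point, with $\theta$ written in the induced trivialization. Proposition \ref{prop_local} shows that $\theta^{-1}$ is regular at $y$. As $y$ is arbitrary, this proves (1).

Now suppose that $\cL|_Y\otimes\omega_Y^{-1}$ is trivial. Then $\theta^{-1}$ has no zeros, so at each $y$ we have $A\simeq A'\times A''$ with $A'\simeq\REnd_R(V)$. We first make this decomposition global.

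Let $\cZ\subset\cH^0(\cA)$ be the coherent subalgebra of sections which are central in $\cH^\ast(\cA)$, and let $\cI\subset\cZ$ be the ideal of sections which vanish at $\eta$. The henselian stalk of $\cI$ at $y$ is $I'\times Z''$, where $Z=Z'\times Z''$. By Lemma \ref{lem_nilpotent} and quasi-compactness, $\cI^m=\cI^{m+1}$ for $m\gg0$. This ideal is generated by a unique idempotent $\epsilon\in\Gamma(P,\cZ)$, whose stalk at each $y$ is the identity of $A''$.

Consider the multiplicative spectral sequence
$$E_2^{p,q}=H^p(P,\cH^q(\cA))\Rightarrow\Ext^{p+q}(G,G).$$
The idempotent $\epsilon$ is central, so on each page $d\epsilon=2\epsilon\,d\epsilon$. Since $(1-2\epsilon)^2=1$, this gives $d\epsilon=0$. Thus $\epsilon$ lifts to $\End(G)$. The kernel of $\End(G)\to\Gamma(P,\cH^0(\cA))$ is nilpotent, so the lift can be chosen idempotent. This splits $G=G'\oplus G''$, and $\sHom(G',G'')=\sHom(G'',G')=0$ because $\epsilon$ is central. Hence $\cC=\cC'\times\cJ$, where $G'$ and $G''$ are local generators of the two factors. The factor $\cJ$ vanishes at $\eta$.

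The henselian stalk of $\cC'$ at $y$ is $\Perf(A')$. It has a generator whose derived endomorphism algebra is $R$. The structure map $S\to R$ of this algebra is $R$-linear and kills a power of $(v)$. Since $R$ is reduced, it is the quotient by $(v)$. This generator spreads out to a trivialization of $\cC'$ on an \'etale neighborhood of $y$. So the geometric locus of $\cC'$ is all of $Y$, and Lemma \ref{lem_gerbe} gives $\cC'\simeq\Perf(Y,\alpha)$.

Finally, if $\cJ\neq0$ then the projection to $\cJ$ is a nontrivial idempotent in $\HH^0(\cC)$.
\end{proof}

\section{Constructing the action of $\Perf(Y)$}\label{sect_action}

In this section we prove Proposition \ref{prop_action}. We identify $\cT=\D^b_H(Y)$ with its image in $\cC$. Let $\cE\subset\Fun(\cC,\cC)$ be the full subcategory of functors which preserve $\cT$. Restriction is an exact monoidal functor
$$r:\cE\to\Fun(\cT,\cT).$$
Our task is to lift the action of $\Perf(Y)$ on $\cT$ through $r$.

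\subsection{Functors of finite rank}

For $A,B\in\cT$, put $\Theta_{A,B}=\RHom(A,-)\otimes_kB$. This is an endofunctor of $\cC$, because $\cC$ is proper. Let $\cF\subset\cE$ be the thick subcategory generated by these functors. Every functor in $\cF$ takes values in $\cT$. For $F\in\cE$ we have $F\circ\Theta_{A,B}\simeq\Theta_{A,FB}$, so
\begin{equation}\label{eqn_ideal}
\cE\circ\cF\subset\cF.
\end{equation}

\begin{lem}\label{lem_finite_rank}
The map $\RHom(F,F')\to\RHom(rF,rF')$ is an isomorphism if one of $F,F'\in\cE$ lies in $\cF$. Moreover, for $N\in\cT$ the functor $N\otimes(-)$ on $\cT$ lies in $r(\cF)$.
\end{lem}

\begin{proof}
By the Yoneda lemma, $\RHom(\Theta_{A,B},F)\simeq\RHom(B,FA)$. The Calabi--Yau property gives $\Theta_{A,B}\simeq\RHom(-,A[n])^\vee\otimes B$, so the dual form of the Yoneda lemma gives $\RHom(F,\Theta_{A,B})\simeq\RHom(FA[n],B)$. Both identifications are made by evaluating at an object of $\cT$, and the same formulas hold in $\Fun(\cT,\cT)$. This proves the first claim.

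Integral kernels identify $\Fun(\cT,\cT)$ with a full subcategory of the quasicoherent complexes on $Y\times Y$ supported on $H\times H$. The kernel of $r\Theta_{A,B}$ is $A^\vee\boxtimes B$, and these kernels generate $\D^b_{H\times H}(Y\times Y)$ as a thick subcategory. Since $r$ is fully faithful on $\cF$, it follows that $r(\cF)=\D^b_{H\times H}(Y\times Y)$. This category contains the kernel $\Delta_\ast N$ of $N\otimes(-)$.
\end{proof}

\begin{lem}\label{lem_HH}
We have $\HH^i(\cT)=0$ for $i<0$ and $\HH^0(\cT)=k$.
\end{lem}

\begin{proof}
The kernel of the identity of $\cT$ is $\Delta_\ast\Gamma_H\cO_Y$, and $\Gamma_H\cO_Y=\varinjlim\cO_{mH}^\vee$. So the Hochschild cochains of $\cT$ are
$$\RHom(\Delta_\ast\Gamma_H\cO_Y,\Delta_\ast\cO_Y)\simeq R\varprojlim\RHom(\Delta_\ast\cO_Y,\Delta_\ast\cO_{mH}).$$
This has no negative cohomology, and in degree $0$ it is $\varprojlim H^0(\cO_{mH})$. The limit is $k$, because $H^1(Y,\cO_Y(-mH))=0$ for $m\gg0$ when $n\geq2$.
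\end{proof}

\subsection{Lifting line bundles}

Say that $F\in\cE$ is \emph{close to the identity} if it is joined to the identity by a finite zigzag of morphisms whose cones lie in $\cF$. Let $\cN\subset\cE$ be the full subcategory of finite direct sums of such functors. By \eqref{eqn_ideal}, it is closed under composition.

\begin{lem}\label{lem_close}
For $F,F'\in\cN$ and $i\leq0$, the map $\Ext^i(F,F')\to\Ext^i(rF,rF')$ is an isomorphism. In other words, $r|_\cN$ is fully faithful on mapping spaces.
\end{lem}

\begin{proof}
Let $J(F,F')$ be the fiber of $\RHom(F,F')\to\RHom(rF,rF')$. It is exact in each variable, and by Lemma \ref{lem_finite_rank} it vanishes when either variable lies in $\cF$. So if $F$ and $F'$ are close to the identity, then $J(F,F')\simeq J(\mathrm{id},\mathrm{id})$.

The latter is the fiber of the restriction from the Hochschild cochains of $\cC$ to those of $\cT$. By \eqref{eqn_HH} and Lemma \ref{lem_HH}, this restriction is bijective in degrees $\leq0$ and injective in degree $1$. Hence $J(F,F')$ has no cohomology in degrees $\leq1$, which gives the claim.
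\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_action}]
By Lemma \ref{lem_finite_rank}, the endofunctors of $\cT$ given by $\cO_H(H)[-1]$ and $\cO_H$ lift to objects $F_+,F_-\in\cF$. By the same lemma, the morphisms $\cO_H(H)[-1]\to\cO_Y$ and $\cO_Y\to\cO_H$ lift to morphisms $F_+\to\mathrm{id}$ and $\mathrm{id}\to F_-$. Put
$$\Phi_+=\Cone(F_+\to\mathrm{id}),\qquad\Phi_-=\Cone(\mathrm{id}\to F_-)[-1].$$
These functors are close to the identity, and $r\Phi_\pm\simeq\cO_Y(\pm H)\otimes(-)$.

Let $\cB$ be the ordinary $k$-linear additive monoidal category of finite sums of the line bundles $\cO_Y(mH)$, for $m\in\mathbb{Z}$. The monoidal functor $\cB\to\Fun(\cT,\cT)$ takes values in $r(\cN)$. By Lemma \ref{lem_close} it lifts, uniquely and with all its coherences, to a $k$-linear monoidal functor $\cB\to\cN\subset\cE$.

Now $\cB$ is the category of finitely generated graded free modules over the section ring $\Sigma=\bigoplus_{m\geq0}H^0(Y,\cO_Y(mH))$. Its idempotent complete stable envelope is the category $\Perf^{gr}(\Sigma)$ of perfect graded modules. By the universal property of this envelope \cite{Lu}, we obtain an exact monoidal functor
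$$\rho:\Perf^{gr}(\Sigma)\to\cE,$$
and $r\rho$ is the standard action on $\cT$.

Let $s_0\in\Sigma_1$ be the equation of $H$, and complete it to a homogeneous system of parameters $s_0,\dots,s_n$. The category $\Perf(Y)$ is the idempotent completion of the quotient of $\Perf^{gr}(\Sigma)$ by the thick tensor ideal generated by the Koszul complex
$$\mathrm{Kos}=\mathrm{Kos}(s_1,\dots,s_n)\otimes\Cone(s_0).$$
By the uniqueness of lifts, $\rho(s_0)$ is the natural morphism $\mathrm{id}\to\Phi_+$, whose cone lies in $\cF$. So $\rho(\mathrm{Kos})\in\cF$ by \eqref{eqn_ideal}. But $r\rho(\mathrm{Kos})=0$, and $r$ is fully faithful on $\cF$. Hence $\rho(\mathrm{Kos})=0$, and $\rho$ descends to an exact monoidal functor $\Perf(Y)\to\cE$.

This is the required action. It restricts to the standard action on $\cT$, so $\iota$ is $Y$-linear. The object $\cO_H$ is a twist of $\Cone(s_0)$, so it acts by a functor in $\cF$, which takes values in $\cT$.
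\end{proof}

\section{Applications to birational maps and variation of GIT}\label{sect_applications}

\subsection{Testing a kernel on a divisor}

\begin{proof}[Proof of Corollary \ref{cor_criterion}]
Let $\Phi^L$ and $\Phi^R$ be the adjoints of $\Phi$. For $y\in H$, the cone $C_y$ of $\Phi^L\Phi\cO_y\to\cO_y$ satisfies $\RHom(C_y,\cO_{y'})=0$ for all $y'\in H$. So its support misses $H$. It follows that $\RHom(\cO_y,B)\simeq\RHom(\Phi\cO_y,\Phi B)$ for all $y\in H$ and all $B\in\D^b_H(Y)$.

This says that the cone of $B\to\Phi^R\Phi B$ also has support disjoint from $H$. Hence $\Phi$ is fully faithful on $\D^b_H(Y)$, and Theorem \ref{thm_prelim} applies. For the last assertion, choose $H$ to avoid the finite set.
\end{proof}

Suppose that $X$ and $Y$ are birational, and that the kernel of $\Phi$ is the structure sheaf of the graph over a dense open subset of $Y$. Then every $\Phi\cO_y$ has the numerical class of a point, so the numerical hypothesis is automatic. The $\Ext$ condition holds for pairs of points in that open subset, once it is shrunk so that the birational map is an isomorphism there. What is left of the conjecture is the choice of the kernel near the remaining points of $H$.

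The next examples explain some of the hypotheses of Theorem \ref{thm_main}.

\begin{ex}
The derived category of the blowup of $Y$ at a point outside $H$ contains $\D^b_H(Y)$. So the Calabi--Yau condition cannot be dropped. Nor can the smoothness of $Y$ away from $H$: a projective small resolution $X\to Y$ of a nodal Calabi--Yau threefold is an isomorphism near a general ample divisor of $Y$.
\end{ex}

\begin{ex}
Let $Y$ be a K3 surface with a Brauer class $\alpha$, and let $H$ be a smooth ample curve. The groups $H^2(H,\Gm)$ and $H^2(H,\cO_H(-mH))$ vanish, so there is an $\alpha$-twisted line bundle on the completion of $Y$ along $H$. It embeds $\D^b_H(Y)$ in $\Perf(Y,\alpha)$. Thus every Brauer class occurs when $n=2$.
\end{ex}

\subsection{Recognizing a phase of a Landau--Ginzburg model}

Let a torus $T$ act on a smooth projective-over-affine variety $Z$ whose canonical bundle is $T$-equivariantly trivial. Let $W$ be a $T$-invariant function which has weight $2$ for a commuting action of $\Gm$. For an invariant open subset $Z'\subset Z$, write $\operatorname{B}(Z')$ for the category of singularities of $(W^{-1}(0)\cap Z')/(T\times\Gm)$, before idempotent completion. By \cite[Corollary 4.8 and Example 5.7]{HL15}, the category $\operatorname{B}(Z^{ss})$ is the same for all generic linearizations.

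To obtain an equivalence between varieties from this, one must identify two of these phases with derived categories. That usually requires a description of the potential and the stabilizers along the whole critical locus; see for instance \cite{KM24}. Theorem \ref{thm_purity} shows that a description over an open set is enough.

\begin{cor}
Suppose that one generic phase is equivalent to $\D^b(X)$, for a Calabi--Yau manifold $X$ of dimension $n$. In another generic phase, let $Z'\subset Z^{ss}$ be an invariant open neighborhood of the critical locus of $W$, and let $f:Z'\to P$ be a $(T\times\Gm)$-invariant morphism to a smooth connected projective variety. Let $Y$ be the closure of the image of the critical locus. Assume that
\begin{itemize}
\item $Y$ is smooth, connected, of dimension $n$, and not uniruled, and
\item for some open $U\subset P$ meeting $Y$ and some Brauer class $\beta$, there is a $U$-linear equivalence $\operatorname{B}(f^{-1}U)\simeq\Perf(Y\cap U,\beta)$.
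\end{itemize}
Then $\omega_Y\simeq\cO_Y$, the class $\beta$ extends to a Brauer class $\alpha$ on $Y$, and $\D^b(X)\simeq\Perf(Y,\alpha)$.
\end{cor}

\begin{proof}
A category of singularities depends only on a neighborhood of the singular locus \cite{Or04}. So $\cC=\operatorname{B}(Z')$ is equivalent to $\D^b(X)$. Pullback along $f$ makes it $P$-linear, and it is Gorenstein with canonical bundle $\cO_P$. Its support lies in $Y$ and contains $Y\cap U$, so it equals $Y$. Its geometric locus contains $Y\cap U$.

Equivariant coherent sheaves extend from invariant open subsets, so $\cC\to\operatorname{B}(f^{-1}U)$ is essentially surjective. In particular some object has nonzero rank. By Theorem \ref{thm_purity} the bundle $\omega_Y^{-1}$ has a nonzero section, which has no zeros because $Y$ is not uniruled. The second part of that theorem now gives the equivalence, and restricting it to $U$ identifies $\alpha|_{Y\cap U}$ with $\beta$.
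\end{proof}

\end{document}
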